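\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dN}{\mathbb N}
\newcommand{\dL}{\mathbb L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}
\title{Infinite graphs with non-negative curvature\\ are quasi-isometric to polyhedral cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
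Bounded-degree graphs satisfying $\CD(0,\infty)$ were recently shown to grow polynomially. We determine their large-scale shape: each infinite one is quasi-isometric to a non-negatively curved polyhedral cone, of dimension at most half the maximum degree. In particular, a bound on the degree leaves only finitely many quasi-isometry classes. No symmetry or regularity is assumed, and the analogous statement for manifolds is false. The proof rests on a rigidity phenomenon: on such graphs, approximate splittings are exact, and singularities cannot drift along them.
\end{abstract}

\section{Introduction}

Let $G$ be a simple connected graph with degrees at most $d$. We write $\dist$ for its metric, $B(x,r)$ for an open ball and $\vol(x,r):=\#B(x,r)$. The Laplacian is $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$, and the Bakry--\'Emery operators \cite{BE} are given by
\begin{align*}
2\Gamma(f,g)&:=\Delta(fg)-f\Delta g-g\Delta f,\\
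2\Gamma_2(f,g)&:=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(g,\Delta f).
\end{align*}
We abbreviate $\Gamma(f,f)$ to $\Gamma(f)$, and similarly for $\Gamma_2$. The graph satisfies $\CD(0,\infty)$ if $\Gamma_2(f)\ge0$ for all $f$. Let $\cG_d$ be the class of such graphs. It contains the Cayley graphs of degree at most $d$ of abelian groups \cite{KKRT}.

Cushing, Liu and Peyerimhoff \cite{CLP} conjectured that the members of $\cG_d$ grow polynomially. Blachar, Pajot and Salez \cite{BPS} proved this for edge-regular graphs, building on \cite{Mu,PR}. The general case is due to Guo, Huang and Huang.

\begin{theorem}[Doubling and Poincar\'e, \cite{GHH}]\label{th:ghh}
There is $C=C(d)$ such that for all $G\in\cG_d$, all $x$, all $r\ge1$ and all $f$,
\[
\vol(x,2r)\le C\,\vol(x,r),\qquad \min_{a\in\dR}\sum_{B(x,r)}(f-a)^2\le Cr^2\sum_{B(x,2r)}\Gamma(f).
\]
\end{theorem}

Ding, Liu and Zhou \cite{DLZ} then obtained the sharp bound $\vol(x,r)\le Cr^{\lfloor d/2\rfloor}$. These estimates match the Riemannian ones, but they leave open the question behind the conjecture: what does a non-negatively curved graph look like? For manifolds there is no simple answer. Convex surfaces of revolution already realize every growth exponent between $1$ and $2$, and under non-negative Ricci curvature the tangent cone at infinity need not be unique \cite{CC}. For graphs, the closest classification that we know concerns Ollivier's curvature: a non-negatively curved \emph{transitive} graph of polynomial growth is quasi-isometric to $\dZ^k$ \cite{BB}. We answer the question for all infinite members of $\cG_d$.

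A \emph{polyhedral cone} of dimension $k$ is a connected length space obtained from finitely many convex polyhedral cones of $\dR^k$, its \emph{chambers}, by gluing some of their facets in pairs by linear isometries. Two metric spaces are \emph{quasi-isometric} if there is a map between them that preserves distances up to multiplicative and additive constants, and whose image is within bounded distance of every point.

\begin{theorem}[Large-scale structure]\label{th:main}
Every infinite graph $G\in\cG_d$ is quasi-isometric to a polyhedral cone $X$ of dimension $k\le d/2$. This cone has non-negative curvature in the sense $\RCD(0,k)$, and its number of faces is bounded by a function of $d$.
\end{theorem}

A barycentric subdivision shows that $X$ is bi-Lipschitz to a union of boundedly many orthants, glued along faces. In dimension at most two, $X$ is a cone over one point, two points, a segment or a circle. This gives the following.

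\begin{corollary}[Finiteness]
For each $d$, the infinite graphs in $\cG_d$ fall into finitely many quasi-isometry classes. For $d\le5$, each of them is quasi-isometric to $\dN$, $\dZ$, $\dZ\times\dN$ or $\dZ^2$.
\end{corollary}

Other cones occur in higher dimension, as Section \ref{sec:ex} shows. Theorem \ref{th:main} does not follow from a description of scaling limits, because these ignore features of sublinear size: a paraboloid rescales to a half-line without being quasi-isometric to it. The main task is to rule out such features at every intermediate scale.

Our quasi-isometry constants depend on $G$, so the theorem says nothing about finite graphs. We expect, but do not prove, a uniform version.

\begin{conjecture}
Every graph in $\cG_d$ is quasi-isometric, with constants depending only on $d$, to a non-negatively curved polyhedral space.
\end{conjecture}

Section \ref{sec:par} shows that almost parallel forms can be rounded to parallel ones. Section \ref{sec:lim} deduces exact versions of the splitting maps of Cheeger and Colding \cite{CC}, and shows that $G$ has the same dimension at all large scales. Section \ref{sec:main} proves that singularities do not drift, and constructs the quasi-isometry.

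\section{Parallel forms}\label{sec:par}

The letters $c,C$ denote positive constants that do not depend on the scale. Let $P_t=e^{t\Delta}$, with kernel $p_t$. By Theorem \ref{th:ghh} and \cite{Del}, two-sided Gaussian bounds and the parabolic Harnack inequality hold. We use their standard consequences: non-negative harmonic functions are constant, non-negative subharmonic functions satisfy the mean value inequality, and on an infinite graph, for some $\gamma>0$,
\begin{equation}\label{FK}
\sum f^2\le Cr^2\Big(\frac{\#A}{\vol(x,r)}\Big)^{\gamma}\sum\Gamma(f)\qquad\text{if }\mathrm{supp}f\subset A\subset B(x,2r).
\end{equation}

A \emph{form} is an antisymmetric function $\alpha$ on oriented edges, such as $\nabla f(x,y):=f(y)-f(x)$. We set $\dv\alpha(x):=\sum_{y\sim x}\alpha(x,y)$. We write $\mu_x(\alpha)\in\dR^d$ for the list of the values $\alpha(x,y)$, padded with zeros and sorted; for vector-valued forms it is a multiset. The form is \emph{closed} if it sums to zero around all cycles of length $3$ and $4$. It is then a gradient on the edges involved in $\Gamma_2(\cdot)(x)$. So $\Gamma(\alpha)$ and $\Gamma_2(\alpha)$ make sense, and $\Delta\Gamma(\alpha)=2\Gamma_2(\alpha)$ when $\dv\alpha=0$.

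\begin{definition}[Parallel forms]
A closed form $\theta$ is \emph{parallel} on a set if $\Gamma_2(\theta)$ vanishes there. A function is \emph{affine} if its gradient is parallel. For vector-valued objects, this applies to each coordinate.
\end{definition}

Since $\Gamma_2\ge0$, parallel forms make up a vector space. If $f$ vanishes at $x$ and its neighbors, then $4\Gamma_2(f)(x)=\sum_{y\sim x}\sum_{z\sim y}f(z)^2$. Hence a form that is parallel on a connected set is determined by its values at one vertex, and this vector space has dimension at most $d$.

The next lemma shows that parallel forms behave like coordinates on an abelian group. The bound $d/2$ that it implies for the dimension of the space of affine functions modulo constants appears in \cite{DLZ}. The commutator argument is of Kleinecke--Shirokov type.

\begin{lemma}[Commutation]\label{lm:comm}
There is $\rho=\rho(d)$ such that if $G\in\cG_d$ and a vector-valued form $\Theta$ is parallel on $B(z,\rho)$, then the following hold on $B(z,4)$.
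\begin{enumerate}
\item The multiset $\mu_x(\Theta)$ is symmetric and independent of $x$. In particular, $\dv\Theta=0$.
\item The matrices $A_s(x,y):=\mathbf 1\{\Theta(x,y)=s\}$, $s\ne0$, commute with $\Delta$ and with each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\Theta$ is parallel everywhere. The universal cover of $G$ with its $3$- and $4$-cycles filled in belongs to $\cG_d$ \cite{KMY}, so we may assume that $\Theta$ is a gradient. Let $f$ be a scalar affine function, put $h:=\Delta f$, and view functions as diagonal matrices. Since $2\Gamma(f,\cdot)=[\Delta,f]-h$, the identity $\Gamma_2(f,\cdot)=0$ reads
\[
[\Delta,[\Delta,f]]-2[\Delta,h]+(\Delta h)=0 .
\]
The middle term is antisymmetric and the others are symmetric. So $h$ is constant and $[\Delta,[\Delta,f]]=0$. The diagonal of the last matrix is $-2h$, whence $h=0$. Thus $\Gamma(f)$ is harmonic, hence constant, and $f$ is Lipschitz.

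Let $L_0:=\Delta$ and $L_{m+1}:=[L_m,f]$. These are bounded operators with entries $\Delta(x,y)(f(y)-f(x))^m$. We show that $c_{a,b}:=[L_a,L_b]$ vanishes, by induction on $m=a+b$. The case $m\le1$ is known. For $m\ge2$, commuting the induction hypothesis with $f$ gives $c_{a+1,b}=-c_{a,b+1}$ when $a+b=m-1$. So all the $c_{a,m-a}$ equal $\pm c_{0,m}$. One of them, $c_{1,m-1}$, commutes with $\Delta$. Hence $t\mapsto e^{it\Delta}L_me^{-it\Delta}$ is affine and bounded, and $c_{0,m}=0$.

The power sums $L_m\mathbf 1$ are therefore bounded and harmonic, hence constant. For odd $m$ they are divergences of bounded forms, so they vanish by polynomial growth. This proves Item 1. Item 2 follows because each $A_s$ is a linear combination of the $L_m$. The vector-valued case follows by taking a generic linear combination of the coordinates.

Finally, in a given rooted graph, the spaces of forms parallel on $B(z,R)$ decrease with $R$. They stabilize at the space of globally parallel forms. So some finite $R$ works for this graph, and for every graph with the same ball of radius $R+2$. We conclude by compactness of the set of rooted graphs in $\cG_d$.
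\end{proof}

Put $g_\alpha(z):=\sum_{B(z,\rho)}\Gamma_2(\alpha)$. There are only finitely many balls of radius $\rho+2$. So a closed form $\alpha$ is within $C\sqrt{g_\alpha(z)}$ of a form that is parallel on $B(z,\rho)$. Consequently, for $y\sim z$,
\begin{equation}\label{mu}
(\dv\alpha(z))^2+|\mu_z(\alpha)-\mu_y(\alpha)|^2\le Cg_\alpha(z).
\end{equation}
Let $\theta$ be parallel and bounded, and let $D_\theta f:=\Gamma(\theta,\nabla f)$. By Lemma \ref{lm:comm}, such operators are antisymmetric and commute. Hence the bilinear expression $D_\theta\Gamma(\alpha,\beta)-\Gamma(\alpha,\nabla\Gamma(\theta,\beta))-\Gamma(\beta,\nabla\Gamma(\theta,\alpha))$ vanishes when either argument is parallel, and
\begin{equation}\label{leib}
|D_\theta\Gamma(\alpha)-2\Gamma(\alpha,\nabla\Gamma(\theta,\alpha))|\le Cg_\alpha .
\end{equation}

For Lipschitz $f$, the function $\mathsf A_t(\tau):=P_\tau[(P_{t-\tau}f)^2]$ has derivatives $2P_\tau\Gamma(P_{t-\tau}f)$ and $4P_\tau\Gamma_2(P_{t-\tau}f)$. Since $g_\alpha\le CP_1\Gamma_2(\alpha)$, inequality (\ref{mu}) gives
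\begin{equation}\label{BE}
\mathsf A_{t+1}''(\tau+1)\ge cP_\tau\big[(\Delta P_{t-\tau}f)^2\big].
\end{equation}
Integrating yields $t(\Delta P_tf)^2\le C\|\Gamma(f)\|_\infty$; estimates of this kind are in \cite{GHH}. Apply $P_{c\ell^2}$ to a Lipschitz cut-off and compose with a smooth function. This produces cut-offs $\zeta$ between concentric balls whose radii differ by $\ell$, with $|\nabla\zeta|\le C/\ell$ and $|\Delta\zeta|\le C/\ell^2$. It follows that closed divergence-free forms satisfy
\begin{equation}\label{int}
\max_{B(x,r)}\Gamma(\alpha)+r^2\avg_{B(x,r)}\Gamma_2(\alpha)\le C\avg_{B(x,2r)}\Gamma(\alpha).
\end{equation}
In particular, a harmonic function bounded by $1$ on $B(x,4r)$ has gradient $O(1/r)$ on $B(x,r)$.

From now on, $G\in\cG_d$ is a fixed infinite graph. Vertices, scales and functions depend on an index that we omit, and limits are taken along a non-principal ultrafilter. \emph{Fixed} means independent of the index, and $a\ll b$ means $a/b\to0$.

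The next proof combines De Giorgi's iteration with a discrete form of the stress-energy identity for harmonic maps.

\begin{lemma}[Rounding]\label{lm:round}
Let $r\to\infty$, and let $\alpha$ be uniformly bounded, closed and divergence-free on $B(x,2r)$. Suppose that $\avg_{z\in B(x,2r)}|\mu_z(\alpha)-\mu|^2\to0$ for a fixed $\mu$. Then there is a parallel form $\theta$ on $B(x,r)$, with $\mu_z(\theta)=\mu$, such that $\alpha-\theta\to0$ uniformly.
\end{lemma}

\begin{proof}
Let $\theta$ be obtained by rounding $\alpha$ to the nearest element of $\{0,\pm\mu_1,\dots,\pm\mu_d\}$. Put $u(z):=\frac12|\mu_z(\alpha)-\mu|^2$ and $g:=\Gamma_2(\alpha)$. Sums of at most $d+4$ of these elements take finitely many values. So there is $\eta_0>0$ with the following property. If $u\le\eta_0$ at $z$ and its neighbors, then $\theta$ is closed on the short cycles through $z$, and at those vertices $\dv\theta=0$ and $\mu(\theta)=\mu$. In that case $\theta$ is parallel at $z$, and $u=\Gamma(\alpha-\theta)$ satisfies $\Delta u(z)=2g(z)$. It remains to show that $u\le\eta$ on $B(x,r)$ for every small fixed $\eta$.

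Take levels $\eta/2\le a<a+h\le\eta$, a cut-off $\zeta$ of width $\ell$, and $\phi:=\zeta^2$. Let $A$ be the set of vertices with $u>a$ within distance $\rho+4$ of the support of $\zeta$. Let $\beta(0)=0$, with $\beta'=1$ below $a$, $\beta'=0$ above $a+h$, and $\beta'$ affine in between. Put $\chi:=\beta'(u)$. We claim that
\begin{equation}\label{cacc}
\sum\zeta^2\Gamma(\chi)\le Ch^{-2}\ell^{-2}\,\#A .
\end{equation}

Concavity gives $\Delta\beta(u)\le\chi\Delta u-h\Gamma(\chi)$. So $q:=2g-\Delta\beta(u)-h\Gamma(\chi)$ is non-negative except possibly at \emph{jumps}: vertices with $\chi>0$ that have a neighbor where $u>\eta_0$. Everywhere $q\ge2g-C\eta$, because $0\le\beta\le\eta$. By (\ref{mu}), each jump $z$ is within distance $\rho$ of a vertex $y$ with $g(y)\ge c$, where $c$ does not depend on $\eta$. For small $\eta$, the positive value $q(y)$ compensates all nearby jumps, up to the error in $\phi(z)\le2\phi(y)+C\ell^{-2}$. Since $2g=\Delta\Gamma(\alpha)$, we obtain
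\begin{equation}\label{half}
h\sum\phi\,\Gamma(\chi)\le\sum\Delta\phi\,\big(\Gamma(\alpha)-\beta(u)\big)+C\ell^{-2}\#A .
\end{equation}

Let $\omega(z,y):=\chi(z)\chi(y)\theta(z,y)$. Away from $A$ and its neighbors, $\Gamma(\alpha)-\beta(u)=2\Gamma(\omega,\alpha)-\frac12|\mu|^2$. So the sum on the right of (\ref{half}) is $2\sum\Delta\phi\,\Gamma(\omega,\alpha)+O(\ell^{-2}\#A)$. The matrix $T:=\Delta D_\omega+D_\omega^*\Delta$ is symmetric, has range two and has zero row sums. As $\dv\alpha=0$,
\[
\sum\Delta\phi\,\Gamma(\omega,\alpha)=\frac12\sum_{z,z'}T(z,z')\,(\phi(z)-\phi(z'))\,\alpha(z,z'),
\]
where $\alpha(z,z')$ is the sum of $\alpha$ along a path of length at most two. Row $z$ of $T$ is linear in $\omega$. It would vanish if $\omega$ were parallel at $z$ and divergence-free at $z$ and its neighbors. If $\chi>0$ at all these vertices, we compare $\omega$ with $\chi(z)^2\theta$; otherwise we compare it with $0$. In both cases, the row is at most $C$ times the oscillation of $\chi$ on $B(z,3)$. The last sum is therefore at most $C\ell^{-1}\sum(\zeta+\ell^{-1})\sqrt{\Gamma(\chi)}$, summed near $A$. Young's inequality now gives (\ref{cacc}).

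Let $m_j$ be the number of vertices of $B(x,r+r/j)$ with $u>\eta-\eta/(j+1)$, divided by $\vol(x,r)$. Applying (\ref{FK}) to $\zeta(1-\chi)$ and using (\ref{cacc}) gives $m_{j+1}\le Cj^8m_j^{1+\gamma}$ for $j\le C\log r$. Since $m_1\to0$, we get $m_j\le2^{-j}$. By polynomial growth, this forces $m_j=0$ for some $j\le C\log r$.
\end{proof}

\section{Scaling limits}\label{sec:lim}

We use two kinds of diagonal argument. A property that holds for all sequences of vertices holds uniformly. A property that holds for every fixed $\lambda>0$ also holds when $\lambda\to0$ slowly enough. We also use the following facts about $\RCD$ spaces.

\begin{itemize}
\item[(R1)] Consider a conservative strongly local Dirichlet form whose intrinsic metric is complete, doubling and induces the topology. Suppose that functions with $\Gamma\le1$ are continuous, and that $\mathsf A_t''(\tau)\ge\frac4NP_\tau[(\Delta P_{t-\tau}f)^2]$ in the weak sense. Then the space is $\RCD(0,N)$ \cite{AGS,EKS}. Heat kernels of $\RCD(0,N)$ spaces converge under pointed measured Gromov--Hausdorff convergence \cite{AHT}.
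\item[(R2)] In an $\RCD(0,N)$ space, let $u$ be a harmonic map from a ball to $\dR^j$ with orthonormal gradients. On a ball of comparable radius, $u$ is the first factor of an isomorphism onto an open subset of a product $\dR^j\times Z$ \cite[Theorem 3.4]{BNS}. If $u$ is global, the space splits globally \cite{Gi13}.
\item[(R3)] An $\RCD(0,N)$ space $Y$ has a \emph{dimension} $k$: the set $Y^\circ$ of points with unique tangent cone $\dR^k$ has full measure \cite{MN,BS}. This set is connected, and almost every pair of points is joined by a geodesic inside it \cite{Deng}. The other points are called \emph{singular}.
\item[(R4)] In an $\RCD(0,k)$ space with measure $\cH^k$, the volume of $B(y,\lambda)$ divided by the Euclidean one is non-increasing in $\lambda$ and at most $1$. Its limits at $0$ and $\infty$ are the \emph{density} at $y$ and the \emph{asymptotic ratio}. Points of density $1$ lie in $Y^\circ$. If the two limits agree, $Y$ is a metric cone with vertex $y$. Tangent cones are metric cones, and so are blow-downs if the asymptotic ratio is positive \cite{DG}. Finally, $t^{k/2}p_t(y,y)$ is non-decreasing \cite{Ji}.
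\end{itemize}

Let $r\to\infty$. By doubling, the pointed spaces $(G,\dist/r,x)$, with the counting measure divided by $\vol(x,r)$, converge to a proper geodesic space $Y(x,r)$. We call it a \emph{scaling limit}.

\begin{lemma}[Curvature of scaling limits]\label{lm:rcd}
The kernels $\vol(x,r)\,p_{r^2t}$ converge to the heat kernel of an $\RCD(0,N)$ metric on $Y(x,r)$. This metric is bi-Lipschitz to the limit of $\dist/r$. Both $N$ and the bi-Lipschitz constant depend only on $d$.
\end{lemma}

\begin{proof}
The kernels are equicontinuous by the Harnack inequality. Their limit is a conservative symmetric heat kernel with two-sided Gaussian bounds, so its Dirichlet form is regular and strongly local. Inequality (\ref{BE}) passes to the limit. By the upper Gaussian bound, a $1$-Lipschitz function has $\Gamma\le C$. Conversely, if $\Gamma(f)\le1$, then $f$ has variance at most $2t$ under $p_t(y,\cdot)$. The lower Gaussian bound then gives $|P_tf(y)-P_tf(z)|\le C\sqrt t$ at distance $\sqrt t$. Chaining and letting $t\to0$ shows that $f$ is $C$-Lipschitz. So (R1) applies.
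\end{proof}

We always give $Y(x,r)$ this intrinsic metric. By (R1) and a diagonal argument, limits of scaling limits are scaling limits. In particular, $Y(x,\lambda r)$ is a tangent cone of $Y(x,r)$ when $\lambda\to0$ slowly. Local identities for the Laplacian also pass to the limit: if $f$ and $r^2\Delta f$ converge locally uniformly on an open set and $r\nabla f$ is bounded, multiply $f$ by a cut-off and use Duhamel's formula.

\begin{lemma}[Splittings come from parallel forms]\label{lm:split}
Suppose that $Y(x,r)=\dR\times Z$, with first coordinate $u$. For each fixed $R$, there are a harmonic function $H$ and a parallel form $\theta$ on $B(x,Rr)$ such that $H/r\to u$ and $\nabla H-\theta\to0$ uniformly. Moreover, $\mu_z(\theta)$ is fixed.
\end{lemma}

\begin{proof}
Choose uniformly Lipschitz functions $f$ with $f/r\to u$. The convex functions $\tau\mapsto r^{-2}\mathsf A_{r^2}(r^2\tau)(x)$ converge to $u(x)^2+2\tau$. So their second derivatives tend to $0$ at some $\tau\in[\frac14,\frac34]$. For $\tilde f:=P_{r^2(1-\tau)}f$, we have $\tilde f/r\to u$, and the Gaussian lower bound gives $r^2\avg\Gamma_2(\tilde f)\to0$ on $B(x,16Rr)$. By (\ref{mu}) and the Poincar\'e inequality, $\mu_z(\nabla\tilde f)$ converges in mean square to a fixed $\mu$, and $r\Delta\tilde f\to0$ in mean square. Let $H$ be the harmonic replacement of $\tilde f$ on $B(x,8Rr)$. Then $\nabla(H-\tilde f)\to0$ in mean square by (\ref{FK}), and $\nabla H$ is bounded on $B(x,2Rr)$ by (\ref{int}). Apply Lemma \ref{lm:round}.
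\end{proof}

\begin{definition}[Charts]
A \emph{chart} of rank $k$ is a ball with an affine map $F$ from it to $\dR^k$ such that $\Gamma(F^a,F^b)=\delta_{ab}$. Its \emph{core} is the concentric ball that is smaller by a large factor depending only on $d$.
\end{definition}

The form in Lemma \ref{lm:split} need not be a gradient, since it may have small periods around loops that are invisible in the limit. The next lemma removes these periods.

\begin{lemma}[Euclidean limits come from charts]\label{lm:chart}
If $Y(x,r)=\dR^k$, then $B(x,r)$ carries a chart of rank $k$.
\end{lemma}

\begin{proof}
Write $B_R:=B(x,Rr)$. Fix a large $R$ and a much larger $\Lambda$. Replacing $r$ by $\Lambda^jr$ for some $j\le d$, we may assume that every parallel form on $B_1$ extends to $B_\Lambda$. Lemma \ref{lm:split} gives $H=(H^a)$ and $\Theta=(\theta^a)$ on $B_\Lambda$. The form $\Theta$ takes its values in a fixed finite symmetric set. Passing to the limit in $\Delta(H^aH^b)=2\Gamma(H^a,H^b)$ shows that $\Gamma(\theta^a,\theta^b)=\delta_{ab}$. For a closed form $\theta$ on $B_\Lambda$, put
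\[
N_R(\theta):=\min_f\max_{B_R}|\theta-\nabla f|=\sup_{w}\frac{|\theta(w)|}{|w|},
\]
where $w$ ranges over closed walks in $B_R$ and $\theta(w)$ is the period.

\emph{Step 1: $N_R(\theta)\le CN_1(\theta)$.} Let $\kappa$ be a small constant, and choose $\xi_0>0$ with $\xi_0N_1(\theta)\le\kappa/r$. For $0\le\xi\le\xi_0$, twist $\Delta$ and the $A_s$ of $\Theta$ by multiplying their entries by $e^{i\xi\theta(z,y)}$. They still commute, because $\theta$ is closed. Locally the twist can be gauged away, so (\ref{int}) applies to twisted harmonic functions.

Let $f$ realize $N_1(\theta)$, and let $\psi_0$ be the twisted harmonic replacement of $e^{-i\xi f}$ on $B_1$. Then $|\psi_0|\le1$, and its twisted gradient has mean square at most $C\kappa^2/r^2$. By (\ref{FK}) and (\ref{int}), $|\psi_0|\ge1-C\kappa$ on $B_{1/4}$.

Given a target point within distance $CRr$ of $x$, choose non-zero values $s_1,\dots,s_n$ of $\Theta$, with $n=O(r)$, whose partial sums follow the segment from $0$ to $H(x)-H(\text{target})$. Let $\psi_j$ be obtained from $\psi_{j-1}$ by applying the twisted $A_{s_j}$, divided by its number of non-zero entries per row. With $\eps:=\max|\nabla H-\Theta|=o(1)$, commutation shows that $\psi_j$ is twisted harmonic on
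\[
\{z:\ |H(z)+s_1+\dots+s_j-H(x)|\le 2cr-j\eps\}.
\]
Its twisted gradient is thus $O(1/r)$ on the smaller set where $2c$ is replaced by $c$, and on the neighbors of that set. Each averaging step decreases the minimum of $|\psi_j|^2$ over the smaller set by at most a variance, which is $O(r^{-2})$. So $|\psi_n|\ge1/2$ on a ball of radius $c'r$ around the target.

On that ball, the argument of $e^{i\xi\theta(z,y)}\psi_n(y)/\psi_n(z)$ is a form of size $O(1/r)$. Its periods equal those of $\xi\theta$ modulo $2\pi$, and hence exactly, by continuity in $\xi$. So $\xi_0|\theta(w)|\le C|w|/r$ for closed walks in that ball. Since the limit is $\dR^k$, any longer closed walk $w$ in $B_R$ is a sum of $O(|w|/r)$ closed walks of length at most $c'r/2$ in $B_{CR}$. Taking $\xi_0$ as large as allowed proves Step 1.

\emph{Step 2: if $N_R(\theta)\le1$, there is a parallel form $\theta'$ on $B_1$ with $|\theta'|\le C$ and $N_1(\theta-\theta')\to0$.} Let $\alpha=\theta-\nabla f$ minimize $\sum\alpha^2$ over the edges of $\{|H-H(x)|\le cRr\}$. It is divergence-free inside this set, so (\ref{int}) bounds $\alpha$ and $r^2\avg\Gamma_2(\alpha)$ in the interior. The functions $b_a:=\Gamma(\theta^a,\alpha)$ are harmonic and locally bounded. They converge locally uniformly to a square-integrable vector field $b$ on a Euclidean ball.

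For smooth $\psi$, the rescaled derivatives $rD_{\theta^a}$ and $r^2\Delta$ of $\psi(H/r)$ converge uniformly to $\partial_a\psi$ and $\Delta\psi$. Since the $D_{\theta^a}$ commute and are antisymmetric, $b$ is curl-free. By minimality, $b$ is orthogonal to all gradients on the ball. So $b=0$, and $r\nabla b_a\to0$ in the interior. By (\ref{leib}), $rD_{\theta^a}\Gamma(\alpha)\to0$ in mean, so $\Gamma(\alpha)$ converges weakly to a constant. Testing $\Delta\Gamma(\alpha)=2\Gamma_2(\alpha)$ against $\psi(H/r)$ gives $r^2\avg\Gamma_2(\alpha)\to0$ in the interior. Now (\ref{mu}), the Poincar\'e inequality and Lemma \ref{lm:round} provide $\theta'$.

\emph{Step 3.} By Steps 1 and 2, each parallel $\theta$ on $B_\Lambda$ admits a parallel $\theta'$ with $|\theta'|\le CN_1(\theta)$ and $N_1(\theta-\theta')\le\frac12N_1(\theta)$. This is uniform in $\theta$, since we may choose the worst one for each index. Iterating, $\theta$ is within $CN_1(\theta)$ of the gradient of an affine function on $B_1$. As $N_1(\theta^a)\to0$, we obtain $k$ affine functions that are almost orthonormal. Their Gram matrix is constant by Lemma \ref{lm:comm}, so we can orthonormalize them.
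\end{proof}

Suppose that the values of $\nabla F$ in a chart generate a lattice $\dL$. Let $n$ be the number of vertices in the core at which $F$ takes the same value as at the center. The \emph{weight} of the chart is $n/\mathrm{covol}(\dL)$.

\begin{lemma}[Flatness]\label{lm:flat}
Let $Y=Y(x,r)$ have dimension $k$, and consider charts of radius $\asymp r$ at distance $O(r)$ from $x$. They have rank at most $k$, and each point of $Y^\circ$ is the center of one of rank $k$. On the core of such a chart, $F/r$ converges to an isometry. All these charts of rank $k$ have the same weight $v$. The counting measure divided by $vr^k$ converges to $\cH^k$, and $Y$ is $\RCD(0,k)$.
\end{lemma}

\begin{proof}
The limit of $F/r$ is harmonic with orthonormal gradients. By (R2), the rank is at most $k$. If it equals $k$, the factor $Z$ is a point, so the core becomes a Euclidean ball with a multiple of Lebesgue measure. At $p\in Y^\circ$, Lemma \ref{lm:chart} gives a chart of radius $\lambda r$ whenever $\lambda\to0$ slowly, and hence for some fixed $\lambda$. So $Y^\circ$ is open and flat.

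By the rank bound, the coordinates of $F$ and the constants span all affine functions on any sub-ball of radius $\asymp r$. Overlapping charts therefore differ by an isometry of $\dR^k$. Affine functions are defined by rational equations, so $\dL$ is a lattice. The fibers of $F$ in the core have diameter $o(r)$. They all have the same size, as one sees by counting edges between two fibers with Lemma \ref{lm:comm}. So overlapping charts have the same weight, which is the number of vertices per unit volume. Since $Y^\circ$ is connected, the weight is constant.

Finally, the Laplacian is the trace of the Hessian on $Y^\circ$, hence almost everywhere. The inequality $\Gamma_2(f)\ge|\mathrm{Hess}f|^2$ of \cite{Gi18} and (R1) give $\RCD(0,k)$.
\end{proof}

\begin{lemma}[No collapse]\label{lm:dim}
All scaling limits of $G$ have the same dimension $k$, with $1\le k\le d/2$. All charts of rank $k$ and large enough radius have the same weight $v$, and the same multiset $\mu(\nabla F)$ up to isometry. Moreover, $\vol(z,r)\asymp r^k$ uniformly in $z$ and $r\ge1$.
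\end{lemma}

\begin{proof}
First take one scale $r\to\infty$. Call a sequence $z$ \emph{thin} if $\vol(z,r)=O(\min_y\vol(y,r))$. Let $k$ be the largest dimension of $Y(z,r)$ over thin sequences. Let it be attained at $x$, with weight $v$, so that $\min_y\vol(y,r)\asymp vr^k$. By (R4), there is $C_1$ such that if $Y(z,r)$ has dimension $k$ and weight $v$, then
\begin{equation}\label{bishop}
\vol(z,\lambda r)\le C_1v(\lambda r)^k\qquad\text{for every fixed }\lambda>0.
\end{equation}
For a small fixed $\eps$, call a vertex $z$ \emph{good} if $\vol(z,r)\le C_1vr^k$ and $B(z,r)$ contains the center of a chart of rank $k$, radius $\eps r$ and weight $v$. The vertex $x$ is good. If some vertex is not, then a good vertex $z$ has a neighbor $z'$ that is not good. Since $z$ is thin, $Y(z,r)$ has dimension exactly $k$ and weight $v$. So $z'$ satisfies (\ref{bishop}), and $B(z',r)$ contains no center of a chart of rank $k$ and radius $\eps r$.

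Suppose that this happens for every $\eps$. A diagonal argument gives $z''$ satisfying (\ref{bishop}), with no chart of rank $k$ and radius $\asymp r$ centered in $B(z'',r)$. It is thin, so its dimension is at most $k$. Since $\vol(z'',\lambda r)\le C\lambda^k\vol(z'',r)$, its dimension is at least $k$. This contradicts Lemma \ref{lm:flat}. So for some $\eps$ all vertices are good, and all limits at scale $r$ have dimension $k$.

Now let $k$ be the largest dimension over all scales. There are arbitrarily large charts of rank $k$. So every scale has a limit of dimension $k$, and hence all limits have dimension $k$. By Lemma \ref{lm:flat}, every large ball contains a chart of comparable radius, and nearby charts of comparable large radii are joined by chains of overlapping cores. Chaining through dyadic scales gives the statements on weights, multisets and volumes. The multiset is symmetric, spans $\dR^k$ and has $d$ elements, so $k\le d/2$.
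\end{proof}

\section{Proof of the main result}\label{sec:main}

From now on, all charts have rank $k$ and are normalized so that $\mu(\nabla F)$ is one fixed multiset $S$. Let $W$ be the group of linear isometries preserving $S$. It has at most $d!$ elements, and contains the linear parts of all transition maps.

On the core of a chart, $F$ is a quasi-isometry with uniform constants. Indeed, a sequence of counterexamples would contradict Lemma \ref{lm:flat} at the scale where it fails. Take all charts of one large fixed radius, and glue small Euclidean balls around the images of their centers by the transition maps. This gives a flat manifold $M$, usually incomplete, with a map to $G$ that is locally a quasi-isometry. We identify points of $M$ with their images.

The \emph{depth} $\delta(x)$ of $x\in M$ is the largest radius of a ball on which its exponential map is defined. In a scaling limit,
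\begin{equation}\label{depth}
\delta/r\ \text{ converges to the distance to the singular set.}
\end{equation}
Indeed, compact subsets of $Y^\circ$ are covered by finitely many cores. Conversely, a point of depth $\gtrsim r$ has injectivity radius $\gtrsim r$, by Lemma \ref{lm:dim} and \cite{CGT}. It is thus the center of a chart of radius $\gtrsim r$, and its limit is not singular.

Suppose that $Y(z,r)$ splits along a unit vector $e$ of some chart, and let $\theta$ be the form of Lemma \ref{lm:split}. It takes finitely many values and is close to a gradient, so its periods on loops of bounded length vanish. Hence it equals $\langle e,\nabla F\rangle$ in that chart, and this identity propagates along paths in $M$. Rescaling $H$ and using (R2), we obtain:
\begin{itemize}
\item[(S)] If $z'$ is joined to that chart by a path of length $O(r)$ in $M$, and $1\ll r'\le r$, then $Y(z',r')$ splits along the parallel transport of $e$.
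\end{itemize}

The \emph{walls} are the hyperplanes $(s-s')^\perp$, where $s\ne s'$ belong to $S\cup\{0\}$. They cut $\dR^k$ into chambers. The fixed space of each element of $W$ is an intersection of walls.

\begin{lemma}[Cones are polyhedral]\label{lm:cone}
Let $\cC$ be a scaling limit that is a metric cone. Then $\cC$ is a polyhedral cone made of copies of chambers of $\dR^k$, and it has no more chambers than $\dR^k$. Each open facet either lies in $\cC^\circ$ and is glued by an element of $W$, or is entirely singular and is called a \emph{mirror}. In particular, only finitely many cones occur, and all densities and asymptotic ratios of scaling limits lie in a finite set $\Sigma$.
\end{lemma}

\begin{proof}
Let $V$ be the gradient of half the squared distance to the vertex. In flat coordinates it is a position vector. So it defines a map $\cC^\circ\to\dR^k/W$ that lifts locally to an isometry and extends continuously to $\cC$.

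We claim that singular points are mapped into walls. Suppose that $V(p)$ lies on no wall. A tangent cone $\cC'$ at $p$ splits along $e:=V(p)/|V(p)|$, and the associated form $\theta$ has multiset $\langle e,S\rangle$ at every vertex. So each oriented edge has a unique label $\Theta\in S$ with $\theta=\langle e,\Theta\rangle$. The form $\Theta$ has multiset $S$ everywhere, so it is divergence-free, and it selects a frame in each chart. Thus the position vector of $\cC'$ is a single-valued map to $\dR^k$, whose gradient is the limit of $\Theta$. Summing $\Theta$ against Lipschitz test functions shows that this map is harmonic on all of $\cC'$. By (R2), $\cC'=\dR^k$, which proves the claim.

Paths in an open chamber can therefore be lifted. So the preimage of the complement of the walls is a disjoint union of copies of chambers. Join a generic point of $\cC$ to all preimages of a generic $y\in\dR^k/W$ by geodesics in $\cC^\circ$. These develop into segments ending at distinct points of the orbit $y$. This bounds the number of chambers.

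The non-singular part of an open facet is open. It is also closed, because a limit point lies between two half-balls and has density $1$. By (R3), distances in $\cC$ are computed by paths in $\cC^\circ$, and these can be pushed off the faces of codimension two. So $\cC$ has the glued metric. Tangent cones and blow-downs are cones, which gives the statement on $\Sigma$.
\end{proof}

\begin{lemma}[Monotonicity across scales]\label{lm:mono}
If $1\ll r'\ll r$, the asymptotic ratio of $Y(z,r')$ is at least the density of $Y(z,r)$ at $z$. For a fixed vertex $o$, every $Y(o,r)$ is a cone with vertex $o$.
\end{lemma}

\begin{proof}
Let $f(r):=\big(v\,(4\pi r^2)^{k/2}p_{r^2}(z,z)\big)^{-1}$. By (R4), $\lambda\mapsto\lim f(\lambda r)$ decreases from the density to the asymptotic ratio of $Y(z,r)$. It suffices to show that $\lim f(r_1)\ge\lim f(r_2)$ whenever $1\ll r_1\le r_2$. If not, choose $a\notin\Sigma$ strictly between these limits. Let $r_3$ be the last scale before $r_2$ at which $f=a$. By monotonicity, $r_3\ll r_2$, and $\lim f(\lambda r_3)=a$ for all $\lambda\ge1$. So $Y(z,r_3)$ has asymptotic ratio $a$, which is impossible.
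\end{proof}

The next two lemmas compare the geometry at the two ends of a straight segment $\gamma\colon[0,T]\to M$. The ratio $T/r$ may be arbitrarily large, so errors must not accumulate along $\gamma$. We write $Y_t:=Y(\gamma(t),r)$, where $t$ ranges over all sequences of times.

\begin{lemma}[Mirrors do not move]\label{lm:mirror}
Let $\lambda>0$ be a small enough constant. Suppose that the unit ball around $\gamma(t)$ in each $Y_t$ is a ball of a half-space. Suppose that the boundary is at distance between $\lambda$ and $2\lambda$, and is parallel to a fixed wall $E$ containing $\gamma'$. Then this distance does not depend on $t$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:split} to tangent cones at the boundary. By a diagonal argument, the projection of $\nabla F$ onto $E$ extends to a parallel form on a ball of radius $\lambda_0r$, for a uniform $\lambda_0$. We take $\lambda$ much smaller than $\lambda_0$. All limits at smaller scales there split off $\dR^{k-1}$ and have positive asymptotic ratio, so they are $\dR^k$ or half-spaces. Thus every long loop is a sum of nearby loops of half its length. As loops of bounded length have zero period, the form is a gradient $\nabla F'$. We continue $F'$ along the tube around $\gamma$.

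Let $w$ be the normal coordinate in the flat part of the tube, increasing away from the boundary and vanishing on $\gamma$. The normal line contains a vector of the lattice $\dL$ generated by $S$. So $\dL$ projects to a lattice in $E$, and the fibers of this projection are arithmetic progressions in $w$, with a common step $h$. Let $\chi$ equal $1$ for $w\le0$ and $0$ for $w\ge h$, and be affine in between. Extend it by $1$ to the vertices on the side of the boundary. Put $m(a):=\sum_{F'(z)=a}\chi(z)$.

Suppose that $n_b\ge1$ elements of $S$ project to $b\ne0$. Count the edges between the fibers over $a$ and $a+b$, using Lemma \ref{lm:comm}. The function $\chi$ varies only in the flat part, where each point of $\dL$ corresponds to $n$ vertices. Hence
\[
n_b\big(m(a+b)-m(a)\big)=-\frac nh\sum_{s\in S\text{ projecting to }b}w(s),
\]
where $w(s)$ is the normal component of $s$. The right-hand side is fixed and independent of $a$. By Lemma \ref{lm:flat}, averages of $m/r$ over boxes of size $\asymp r$ converge to $n/h$ times the distance from $\{w=0\}$ to the boundary. Within one $Y_t$, this distance does not depend on the box. So the right-hand side is zero, and $m$ is exactly constant along the whole tube.
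\end{proof}

We call $\gamma$ a \emph{track} at scale $r\to\infty$ if its depth is at least $cr$ throughout and every $Y_t$ splits along $\gamma'$.

\begin{lemma}[No drift]\label{lm:drift}
Along a track, flowing in the direction $\gamma'$ for time $T$ induces an isometry $Y_0\to Y_T$.
\end{lemma}

\begin{proof}
For fixed $\eps>0$, consider the points of $M$ of depth at least $\eps r$ within distance $r/\eps$ of $\gamma(0)$. Let $U_\eps$ be the component of $\gamma(0)$ in this set. These sets exhaust $Y_0^\circ$, and $\gamma'(0)$ extends to a parallel field on each of them. Flow $U_\eps$ along this field. We \emph{stop} the flow at the first time $t_\eps$ when $\min(\delta,r)$ has doubled or halved at some point, and set $t_\eps=T$ if this never happens.

\emph{Step 1: reduction to depths.} If $t\le t_\eps$ for every $\eps$, the flow induces an injective local isometry $Y_0^\circ\to Y_t^\circ$. By (\ref{depth}), it changes the truncated distance to the singular set by a factor of at most $2$. So paths can be lifted, and the map is onto. By (R3), it extends to an isometry $Y_0\to Y_t$. By a diagonal argument, for small $\eps$ the flow is as close as we wish to a pointed isometry, uniformly in $t\le t_\eps$.

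Call a track \emph{bad} if $\delta(\gamma(t))\ge\delta(\gamma(0))\asymp r$ for all $t$, and $\delta(\gamma(T))\ge(1+c)\delta(\gamma(0))$ for a fixed $c>0$. If the flow is stopped, then a piece of the trajectory of the offending point, possibly reversed, is a bad track. It therefore suffices to exclude bad tracks. Suppose that they exist. For each one, take the smallest asymptotic ratio of the spaces $Y_t$. Let $\sigma\in\Sigma$ be the largest value of this minimum, over all bad tracks at all scales. By a \emph{$\sigma$-cone} we mean a scaling limit that is a cone with vertex of density $\sigma$.

\emph{Step 2: consider a bad track whose asymptotic ratios are all at least $\sigma$. Then some $Y_t$ is a $\sigma$-cone, at a time when the depth is still $\delta(\gamma(0))+o(r)$.} Put $\delta_0:=\delta(\gamma(0))$, and let $\nu$ be a direction in which the geodesic from $\gamma(0)$ ends after length $\delta_0$. Take $1\ll r'\ll r$. The parallel segment $\gamma(t)+(\delta_0-r')\nu$ has depth $r'$ at time $0$, at least $r'$ throughout, and at least $c\delta_0$ at time $T$. Stop it when its depth reaches $2r'$. By (S), it is a bad track at scale $r'$. By the choice of $\sigma$, one of its limits has asymptotic ratio at most $\sigma$. By Lemma \ref{lm:mono}, the corresponding $Y_t$ has a point of density at most $\sigma$. So $Y_t$ is a $\sigma$-cone by (R4), and $\delta(\gamma(t))\le\delta_0+r'$.

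Take a bad track that realizes $\sigma$, and restart it at this time. Now $Y_0=\cC$ is a $\sigma$-cone, all asymptotic ratios are at least $\sigma$, and the depth of $\gamma$ changes by an amount $\gtrsim r$. Fix a small $\eps$.

\emph{Step 3: each $Y_t$ with $t\le t_\eps$ is a $\sigma$-cone.} There are only finitely many $\sigma$-cones, and they are polyhedral. So one that is close to $\cC$ has a vertex close to a given vertex of $\cC$: away from the vertices, small balls have volume ratio at least the next element of $\Sigma$.

Suppose that $Y_{t_1}$ is not a $\sigma$-cone, for some $t_1\le t_\eps$. Flow backwards from $t_1$, with a parameter $\eps'$. As $Y_0$ is not isometric to $Y_{t_1}$, Step 1 shows that this flow is stopped for every small $\eps'$. This produces a bad track. By Step 2, some $Y_t$ met before the stopping time is a $\sigma$-cone. Its vertex is at bounded distance, since $t\le t_\eps$. Letting $\eps'\to0$ shows that $Y_{t_1}$ is a limit of such cones, and hence is a $\sigma$-cone. This is a contradiction.

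\emph{Step 4: the vertex does not move.} Let $t\le t_\eps$. The image of $U_\eps$ in $Y_t$ carries two position vectors: the one transported from $\cC$, and that of the cone $Y_t$ with respect to a nearby vertex. They differ by a small parallel field $b$. The set $U_\eps$ contains the middle part of each chamber and of each non-singular facet of $\cC$, and it comes close to each mirror. So the chambers, gluings and mirrors of $Y_t$ correspond to those of $\cC$, and $b$ extends to a parallel field on $\cC^\circ$. By Lemma \ref{lm:mirror}, applied at a small fixed multiple of $r$ near the middle of each mirror, $b$ is tangent to the mirrors.

The function $\langle b,V\rangle$ on $\cC$ is then harmonic. Indeed, it satisfies the Neumann condition on mirrors, and faces of codimension two have zero capacity. Its gradient has constant norm, so $\cC$ splits along $b$ if $b\ne0$. Moving the vertex of $\cC$ in this direction, we may assume that $b=0$. The flow then agrees on $U_\eps$ with an isometry $\cC\to Y_t$. By (\ref{depth}), depths have changed by $o(r)$. So the flow is never stopped, and the depth of $\gamma$ changes by $o(r)$. This is the desired contradiction.
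\end{proof}

We now construct the model cone. Fix a vertex $o$. By Lemmas \ref{lm:cone} and \ref{lm:mono}, at every scale $r$ beyond some large $r_0$, the graph around $o$ is close to one of finitely many polyhedral cones. For each chamber $K_a$ of the cone at scale $r_0$, choose a unit vector $u_a$ in its interior. Start a straight ray in $M$ in the direction $u_a$, from a point close to $r_0u_a$.

In an exact cone, following such a ray from radius $r$ to $2r$ nearly halves the angle between the position vector and $u_a$. The error made at each doubling tends to $0$. So the rays are defined forever and are asymptotically radial. A single cone approximates the scales $r$ and $2r$ at once. Hence the rays label the chambers at every scale, and the gluing pattern never changes. All the spaces $Y(o,r)$ are therefore one polyhedral cone $X$.

Developing around the $a$-th ray gives a local isometry $\varphi_a$ into $M$, defined far enough out in any closed subcone of the interior of $K_a$. We extend $\varphi_a$ to $x\in K_a$ by developing the half-line $x+\dR_+u_a$ from infinity, whenever this is possible.

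\begin{lemma}[Comparison at all points and scales]\label{lm:compare}
Let $x\in X$ and $r\to\infty$. Each $\varphi_a$ is defined at all points of $K_a$ that are at distance $O(r)$ from $x$ and at distance $\gtrsim r$ from $\partial K_a$. These maps converge to an isometry from the limit of $(X/r,x)$ onto a scaling limit of $G$ at scale $r$.
\end{lemma}

\begin{proof}
We use induction on the least $j$ such that $x$ is within distance $O(r)$ of a face of dimension $j$. The case $j=0$ is the construction of $X$. For $j\ge1$, we may assume that $x$ lies in a $j$-face $\Phi$, at distance $T\gg r$ from its boundary. Let $y(t)=y(0)+te$, $0\le t\le T$, be a shortest segment in $\Phi$ from the boundary to $x$. Then $y(t)$ is at distance $\asymp t$ from the faces of lower dimension. Choose $c_0>0$ such that each $K_a$ contains the ball of radius $c_0$ around $u_a$.

Let $K_a$ be a chamber adjacent to $\Phi$. We claim that
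\[
\gamma_\lambda(t):=\varphi_a\big(y(t)+\lambda u_a\big)
\]
is defined and has depth greater than $c_0\lambda/2$, for all $t\le T$ and $\lambda\ge r$. When $t=O(\lambda)$, the induction hypothesis and (\ref{depth}) give depth at least $(c_0-o(1))\lambda$. If the claim fails, take the first $t$ at which the depth equals $c_0\lambda/2$ for some $\lambda\ge r$. Then $t\gg\lambda$. Choose $t_0\le t$ with $t_0/\lambda\to\infty$ so slowly that the conclusion of the lemma holds at the point $y(t_0)$ and the scale $\lambda$.

For $t_0\le\tau\le t$, the induction hypothesis applies at the point $y(\tau)$ and the scale $\tau$. Let $\eps\to0$ slowly, with $\eps\tau\gg\lambda$. The limit of $G$ there at scale $\eps\tau$ is the tangent cone of $X$ along $\Phi$, which splits along $e$. Apply (S) along the segment from $\gamma_{\eps\tau}(\tau)$ to $\gamma_\lambda(\tau)$. It shows that $Y(\gamma_\lambda(\tau),\lambda)$ splits along $e$. Thus $\gamma_\lambda$ is a track on $[t_0,t]$ at scale $\lambda$. By Lemma \ref{lm:drift}, its final depth is at least $(c_0-o(1))\lambda$. This contradiction proves the claim.

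The same argument now shows that $\gamma_r$ is a track on $[t_0,T]$, for a suitable $t_0\gg r$ such that the lemma holds at $y(t_0)$ and scale $r$. By Lemma \ref{lm:drift}, the flow is an isometry between the limits at its two ends. It carries $\varphi_b(z)$ to $\varphi_b(z+(T-t_0)e)$ for each chamber $K_b$ adjacent to $\Phi$. Indeed, the strip swept out by the half-line $z+\dR_+u_b$ can be developed: by the flow within distance $O(r)$ of the segment, and by the claim beyond that distance. Since $X$ is invariant under the same translation near $\Phi$, the conclusion transfers from $y(t_0)$ to $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lm:compare}, there is a constant $D$ such that $\varphi_a(x+\lambda u_a)$ is defined for all $a$, all $x$ in the closure of $K_a$ and all $\lambda\ge D$. Otherwise a sequence of failures with $\lambda\to\infty$ would contradict the lemma at scale $\lambda$. Define $\Psi\colon X\to G$ by $\Psi(x):=\varphi_a(x+Du_a)$, choosing for each $x$ a chamber that contains it. The point $\Psi(x)$ is within distance $C\lambda$ of $\varphi_a(x+\lambda u_a)$. So at every point and every scale $r\to\infty$, the map $\Psi$ converges to the isometry of Lemma \ref{lm:compare}.

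Apply this with $r$ equal to the distance between two points $x,y\in X$. By Lemma \ref{lm:rcd}, $r/C\le\dist(\Psi(x),\Psi(y))\le Cr$ as soon as $r$ exceeds some constant. Closer pairs are handled by comparing both points with a third one. Finally, suppose that some vertices were at distance $r\to\infty$ from the image of $\Psi$. The limit isometry at scale $r$, based at a nearest point of the image, would not be onto. So $\Psi$ is a quasi-isometry.

The cone $X$ is $\RCD(0,k)$ by Lemma \ref{lm:flat}, and $k\le d/2$ by Lemma \ref{lm:dim}. There are at most $(d+1)^2$ walls, so Lemma \ref{lm:cone} bounds the number of faces in terms of $d$.
\end{proof}

\section{Examples beyond Euclidean spaces and half-spaces}\label{sec:ex}

We finish by showing that the cone in Theorem \ref{th:main} need not be homeomorphic to $\dR^k$ or to a half-space.

\begin{lemma}[Quotient cones occur]
For each finite subgroup $W_0$ of $\mathrm{GL}_k(\dZ)$, some bounded-degree graph satisfying $\CD(0,\infty)$ is quasi-isometric to $\dR^k/W_0$.
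\end{lemma}

\begin{proof}
Take a Cayley graph of $\dZ^k$ with a finite $W_0$-invariant generating set. Form its Cartesian product with five copies of the complete graph on $W_0$. This is a Cayley graph of an abelian group, so it satisfies $\CD(0,\infty)$ \cite{KKRT}. The group $W_0$ acts diagonally, and each non-trivial element moves every vertex by at least $5$. The quotient therefore has the same form $\Gamma_2$ at corresponding vertices. It is quasi-isometric to $\dR^k/W_0$, because the added factors are finite.
\end{proof}

For $k=3$ and $W_0=\{\pm1\}$, we obtain the cone over the projective plane, which is not a topological manifold, with or without boundary. Quasi-isometric cones are homeomorphic, so this graph is quasi-isometric neither to $\dZ^3$ nor to $\dZ^2\times\dN$.

\end{document}
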